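\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PD}{\mathrm{PD}}

\begin{document}

\title{Walls and weak hyperbolization of Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak hyperbolization conjecture for subgroups of mapping class groups: a $3$--dimensional Poincar\'e duality group that embeds in a mapping class group either contains $\Z^2$ or is Gromov hyperbolic. By the recent solution of Cannon's conjecture, in the second case it is the fundamental group of a closed hyperbolic $3$--manifold. Nothing is assumed about the embedding or the Dehn function, and the group is not assumed to be finitely presented.

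For any exact, non-amenable, non-hyperbolic $\PD_3$ group we construct an amenable measured family of one-ended {\sl walls}, and we show that a set of positive measure of pairs of walls meet coarsely in an infinite set. We then show that this cannot happen in a subgroup of a mapping class group without $\Z^2$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $G$ be the fundamental group of a closed aspherical $3$--manifold. By geometrization, either
\begin{itemize}
\item $G$ contains $\Z^2$, or
\item $G$ is a cocompact lattice in $\mathrm{Isom}(\mathbb H^3)$.
\end{itemize}
Wall asked whether Poincar\'e duality alone is responsible for this, so that the same holds for every $\PD_3$ group; see \cite{Wall}. The question has two halves. The first is the {\sl weak hyperbolization conjecture} \cite[Conjecture 1.8]{FLW}: a $\PD_3$ group without $\Z^2$ is Gromov hyperbolic. The second is Cannon's conjecture, which passes from a hyperbolic $\PD_3$ group to a lattice.

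Cannon's conjecture was one of the problems that motivated Mineyev's construction of sharp cross-ratios and flows for hyperbolic groups \cite{Min}. A proof of it has now appeared in the preprint \cite{OAI}. The present paper deals with the other half, where hyperbolicity has to be proved and is not available as a tool.

Our main result, Theorem~\ref{t_main}, is that \emph{a $\PD_3$ subgroup of a mapping class group either contains $\Z^2$ or is hyperbolic}. Together with \cite{OAI} it gives the dichotomy above for these groups. For example, every purely pseudo-Anosov $\PD_3$ group is the fundamental group of a closed hyperbolic $3$--manifold. We do not prove the weak hyperbolization conjecture in general. What we prove for all exact non-amenable $\PD_3$ groups is a measurable substitute for it, Theorem~\ref{t_contact}.

The closest earlier result is due to Kapovich and Kleiner \cite{KK}, who proved the conjecture for $\PD_3$ groups that act geometrically on a $\mathrm{CAT}(0)$ space. They start from a flat in that space. Before geometrization, Gabai and Kazez \cite{GK} had treated $3$--manifolds with a genuine lamination, and Heim and Thomas \cite{HT} have recently studied $\PD_3$ groups by means of quasimorphisms. A subgroup of a mapping class group comes with no convexity. It can be finitely presented and have exponential Dehn function \cite{Bri}. Even inside a hyperbolic group, a finitely presented subgroup need not be hyperbolic \cite{Bra}.

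Mosher and Oertel \cite{MO} turned the failure of the linear isoperimetric inequality into a measured lamination mapped to the space; see also \cite{Gab}. We take the same kind of limit, but for cochains mod~$2$ in place of discs. The result is an invariant measure on cuts of the Cayley graph, which we call a {\sl wall system}. Since it is a limit of finite sets, it is amenable when the group is exact. Poincar\'e duality then makes almost every wall one-ended. If almost every two walls meet in a bounded set, we orient the walls by harmonic functions and obtain an action on an $\R$--tree. The double difference of \cite{Min} shows that its arc stabilizers are trivial, and Rips theory gives a contradiction. Spaces of orientations of measured walls are studied in \cite{CDH}, and harmonic functions are used to nest finite cuts in Gromov's proof of Stallings' theorem \cite{Kap}.

It remains to see that walls do meet in bounded sets. This is a statement about products of amenable actions, and we prove it from acylindricity. For equivalence relations acting on proper hyperbolic spaces the corresponding phenomenon was found by Bowen \cite{Bow}. The division into reducible and irreducible cases in the mapping class group follows Kida \cite{Kida}.

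Section~\ref{s_prelim} fixes the language of cochains and of measure preserving actions. Wall systems are constructed in section~\ref{s_walls}, and the tree in section~\ref{s_tree}. Section~\ref{s_disp} deals with acylindrical actions. The main theorem is proved in section~\ref{s_mcg}. Section~\ref{s_remarks} contains an extension, a description of what remains open, and an index.

\section{Preliminaries}\label{s_prelim}

\subsection{Cochains and cuts}\label{ss_cuts}
Let $\F$ be the field with two elements. We call a group $G$ {\sl admissible} if it is infinite, torsion-free, of type $\mathrm{FP}_2$, and
\[
H^1(G;\F G)=H^2(G;\F G)=0 .
\]
Every $\PD_n$ group with $n\ge3$ is admissible. From now on the letter $G$ denotes an admissible group.

Take a Cayley graph of $G$ with word metric $d$, and attach finitely many free orbits of $2$--cells to get a complex $X$ with $H_1(X;\F)=0$. We identify a cochain with coefficients in $\F$ with its support. Thus a cochain $c$ is a set of cells, possibly infinite, $|c|$ is its cardinality, and $+$ is symmetric difference. The chain complex of $X$ extends to a free resolution of $\F$, and a coboundary vanishes on $2$--cycles. So admissibility gives the following.
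\begin{itemize}
\item[(H1)] Every finite $1$--cocycle equals $\delta D$ for a finite set $D\subseteq G$.
\item[(H2)] If $c$ is a $1$--cochain and $\delta c$ is finite, then $\delta c=\delta p$ for a finite $1$--cochain $p$.
\end{itemize}

A {\sl cut} is a non-empty $1$--cocycle $a$. There are exactly two sets $A\subseteq G$ with $\delta A=a$. They are complementary, and we call them the {\sl sides} of $a$. Two edges are {\sl adjacent} if the attaching map of some $2$--cell runs over both. This makes every $1$--cochain into a graph of bounded degree, so we can speak of its components and ends. Each component of a cut is a cut.

A $1$--cochain $c$ is {\sl minimal} if
\begin{equation}\label{e_min}
|\delta D\cap c|\le|\delta D\setminus c|\qquad\text{for every finite }D\subseteq G .
\end{equation}
A subset of a minimal cochain is minimal. By (H1), a minimal cut is infinite.

\subsection{Cofilling and duality}\label{ss_cofill}
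For a finite $1$--cochain $c$ put $\|c\|:=\min|c+\delta D|$, the minimum being over finite $D\subseteq G$. Then $c$ is minimal if and only if $|c|=\|c\|$. We say that $G$ has {\sl linear cofilling} if there is a constant $k$ with $\|c\|\le k|\delta c|$ for all finite $c$.

A projective resolution $Q_*$ of $\F$ over $\F G$, with $Q_j$ and $Q_{j+1}$ finitely generated and free, satisfies a {\sl linear isoperimetric inequality in dimension} $j$ if there is $k$ such that every boundary $\gamma\in Q_j$ equals $\partial q$ with $|q|\le k|\gamma|$. Kielak and Kropholler show that this does not depend on the resolution, and that for $j=1$ it implies that $G$ is hyperbolic \cite[Proposition 4.1]{KiKr}.

\begin{lemma}\label{l_dual}
A $\PD_n$ group, $n\ge3$, with linear cofilling satisfies a linear isoperimetric inequality over $\F$ in dimension $n-2$. If $n=3$, it is hyperbolic.
\end{lemma}
\begin{proof}
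Extend $C_*(X;\F)$ to a resolution of length $n$ by finitely generated projective modules, and apply $\mathrm{Hom}_{\F G}(\,\cdot\,,\F G)$. By Poincar\'e duality the result is again a projective resolution of $\F$. Its differential from degree $n-1$ to degree $n-2$ is the map $\delta$ from finite $1$--cochains to finite $2$--cochains.
\end{proof}

\begin{lemma}\label{l_split}
An admissible group does not split over a cyclic group.
\end{lemma}
\noindent Here and below the trivial group counts as cyclic.
\begin{proof}
Suppose that $G$ acts minimally, non-trivially and without inversions on a simplicial tree, and that an edge $\varepsilon$ has stabilizer $\langle z\rangle$. Fix a vertex $v$, and let $A$ be the set of all $g$ such that $gv$ lies in a chosen half of the tree bounded by $\varepsilon$. The cut $a=\delta A$ consists of finitely many $\langle z\rangle$--orbits of edges. Both halves contain points of $Gv$ arbitrarily far from $\varepsilon$, so neither side of $a$ lies in $\langle z\rangle D$ with $D$ finite. If $z=1$ this contradicts (H1).

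Otherwise write $a=\sum_{k\in\Z}z^kb$ with $b$ finite. The cochain $h=\sum_{k\ge0}z^kb$ has finite coboundary, so $\delta h=\delta p$ with $p$ finite. Since $b=h+zh$, the cochain $b+p+zp$ is a finite cocycle, equal to $\delta D$ with $D$ finite. Summing its translates gives $a=\delta(\sum_kz^kD)$, a contradiction.
\end{proof}

\subsection{$H$--spaces and mass transport}\label{ss_spaces}
Let $H$ be a countable group. An {\sl $H$--space} is a standard Borel space $W$ with a Borel action of $H$ and an invariant $\sigma$--finite measure $\mu$. All sets and maps are Borel, and we discard invariant null sets freely. If $\Phi\colon W\times H\times H\to[0,\infty]$ is invariant under the diagonal action, then the invariance of $\mu$ gives the {\sl mass transport} identity
\begin{equation}\label{e_mtp}
\int\sum_{h}\Phi(w,1,h)\,d\mu(w)=\int\sum_h\Phi(w,h,1)\,d\mu(w).
\end{equation}
For $E\subseteq W$ put
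\[
S_E(w):=\{h\in H\mid h^{-1}w\in E\}.
\]
Every equivariant map from $W$ to the subsets of $H$ has this form. We call $W$ {\sl dissipative} if for every $E$ of finite measure, $S_E(w)$ is finite for almost every $w$.

\begin{lemma}\label{l_rec}\leavevmode
\begin{itemize}
\item[\rm(a)] Let $E,E'\subseteq W$ and $\mu(E)<\infty$. For almost every $w$ such that $S_E(w)$ is infinite, $S_{E'}(w)$ is empty or infinite.
\item[\rm(b)] Suppose that $W$ is covered by countably many sets $E_i$, and that $S_{E_i}(w)$ is finite for almost every $w\in E_i$. Then $W$ is dissipative.
\end{itemize}
\end{lemma}
\begin{proof}
When $S_{E'}(w)$ is finite and non-empty, put $\Phi(w,x,y)=1/|S_{E'}(w)|$ for $x\in S_E(w)$ and $y\in S_{E'}(w)$. Put $\Phi=0$ in all other cases. The left side of \eqref{e_mtp} is at most $\mu(E)$, so the sum on the right is finite almost everywhere. This is (a), and (b) follows from it.
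\end{proof}

An {\sl extension} of $W$ is an $H$--space with an equivariant map to $W$ that pushes its measure forward to $\mu$. If an extension of $W$ is dissipative, so is $W$. An equivariant map $\kappa\colon W\to\Prob(Z)$ defines an extension that maps equivariantly to $Z$, namely $W\times Z$ with the measure $d\kappa_w(z)\,d\mu(w)$.

\subsection{Amenable spaces and diffuse spaces}\label{ss_amen}
An $H$--space $W$ is {\sl amenable} if there are maps $m_n\colon W\to\Prob(H)$ with
\begin{equation}\label{e_amen}
\|m_n(hw)-h\,m_n(w)\|_1\to0\qquad\text{for all }h\in H,\ w\in W .
\end{equation}
This passes to extensions and to invariant subsets. It also passes to the action of a subgroup $L$: push $m_n$ forward by an $L$--equivariant map $H\to L$. The group $H$ is {\sl exact} if it acts on a non-empty compact metrizable space on which there are continuous maps $m_n$ satisfying \eqref{e_amen} uniformly in $w$. Subgroups and finite products of exact groups are exact. The next lemma is standard.

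\begin{lemma}\label{l_amen}
Let $W$ be an amenable $H$--space.
\begin{itemize}
\item[\rm(a)] If $H$ acts continuously on a non-empty compact metrizable space $K$, then there is an equivariant map $W\to\Prob(K)$.
\item[\rm(b)] If $H$ is non-amenable, then averaging over a finite symmetric generating set has norm less than $1$ on $L^2(W)$. In particular, invariant sets of finite measure are null.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Push $m_n$ forward by an orbit map $H\to K$ and take a weak$^*$ limit.

(b) The isometries $f\mapsto f\sqrt{m_n}$ from $L^2(W)$ to $L^2(W)\otimes\ell^2(H)$ asymptotically commute with $H$. The target is a multiple of the regular representation, so Kesten's criterion applies.
\end{proof}

We call $W$ {\sl diffuse} if no invariant subset of positive measure has an equivariant map to $\Prob(H/C)$ with $C$ cyclic. An extension of a diffuse space is diffuse: given such a map on a part of the extension, extend it by zero, average along the fibers and normalize. If $W$ is diffuse and $W\to H/L$ is equivariant, then the fiber over the trivial coset is a diffuse $L$--space, since an $L$--equivariant map from a part of it to $\Prob(L/C)$ extends by equivariance to a map to $\Prob(H/C)$.

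\section{Wall systems}\label{s_walls}

\subsection{The definition}\label{ss_wall}
\begin{defn}
A {\sl wall system} is a $G$--space $(W,\mu)$ together with an equivariant map $w\mapsto a(w)$ to the set of cuts, such that $\mu\{w\mid e\in a(w)\}<\infty$ for every edge $e$. The cuts $a(w)$ are its {\sl walls}. It is {\sl essential} if there is no equivariant choice $a\mapsto D(a)$ of a side of almost every wall such that $\mu\{w\mid 1\in D(a(w))\}<\infty$.
\end{defn}

An essential wall system has $\mu\ne0$. The next three subsections prove the following.

\begin{prop}\label{p_walls}
If $G$ is exact and does not have linear cofilling, then it has an essential amenable wall system whose walls are connected and one-ended.
\end{prop}

\subsection{A limit of finite cochains}
Choose non-empty finite minimal $1$--cochains $c_n$ with $|\delta c_n|/|c_n|\to0$. Let $\K$ be the space of non-empty sets of edges, with the product topology. It is locally compact and is covered by the compact open sets $\K_e:=\{c\mid e\in c\}$. Let $Y$ be a compact space as in the definition of exactness, pick $y\in Y$, and define invariant measures on $\K\times Y$ by
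\[
\nu_n:=\frac1{|c_n|}\sum_{g\in G}\mathrm{Dirac}(gc_n,gy).
\]
For $U\subseteq\K$ we write $\nu_n(U)$ for $\nu_n(U\times Y)$. Let $\mathcal E$ be a set of representatives for the orbits of edges. The action on edges is free, so $\sum_{e\in\mathcal E}\nu_n(\K_e)=1$. After passing to a subsequence, $\nu_n$ converges vaguely to an invariant Radon measure $\nu$. The measures of compact open sets converge, which has three consequences.
\begin{itemize}
\item $\sum_{e\in\mathcal E}\nu(\K_e)=1$.
\item Almost every $c$ is a cut, since $\nu_n\{c\mid\sigma\in\delta c\}\le|\delta c_n|/|c_n|$ for each $2$--cell $\sigma$.
\item Almost every $c$ is minimal, since for each $D$ the set where \eqref{e_min} fails is compact, open and $\nu_n$--null.
\end{itemize}

\begin{lemma}\label{l_ess}
There is no equivariant choice $c\mapsto D(c)$ of a side of $\nu$--almost every $c$ such that $U:=\{c\mid1\in D(c)\}$ has finite measure.
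\end{lemma}
\begin{proof}
Suppose there is. Choose a compact open set $U'\subseteq\K$ with $\nu(U\triangle U')<1/(2|\mathcal E|)$, and put $D'(c):=\{g\mid g^{-1}c\in U'\}$. Since $U'$ lies in a finite union of sets $\K_e$, each $D'(c_n)$ is finite. The sets
\[
V_e:=\{c\mid e\in c+\delta D'(c)\}
\]
are compact and open. As $c=\delta D(c)$ almost everywhere, $\nu(V_e)\le2\nu(U\triangle U')$, and so $\sum_{e\in\mathcal E}\nu(V_e)<1$. On the other hand, the minimality of $c_n$ gives
\[
\sum_{e\in\mathcal E}\nu_n(V_e)=\frac{|c_n+\delta D'(c_n)|}{|c_n|}\ge1
\]
for all $n$, a contradiction.
\end{proof}

\subsection{Passing to components}
Let $W$ be the set of triples $w=(c,y,a)$, where $c$ is a minimal cut, $y\in Y$, and $a=a(w)$ is a component of $c$. Let $\mu$ be the integral over $\nu$ of the counting measure on components. An edge of $c$ lies in exactly one component, so
\begin{equation}\label{e_mass}
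\sum_{e\in\mathcal E}\mu\{w\mid e\in a(w)\}=1 .
\end{equation}
Thus $W$ is a wall system. It is amenable because it maps to $Y$. Its walls are connected and minimal, hence infinite.

It is also essential. Indeed, suppose $a\mapsto D(a)$ is an equivariant choice of sides with $\mu\{1\in D(a)\}<\infty$. Then for $\nu$--almost every $c$, each vertex lies in $D(a)$ for only finitely many components $a$ of $c$. The sum $D(c):=\sum_aD(a)$ is therefore defined, it is a side of $c$, and $\nu\{1\in D(c)\}\le\mu\{1\in D(a)\}$. This contradicts Lemma~\ref{l_ess}.

\subsection{Ends of walls}
Almost every wall has at most two ends. To see this, multiply $W$ by a Bernoulli shift to make the action free. The pairs $(w,e)$ with $e\in a(w)$, taken modulo $G$, form a probability space by \eqref{e_mass}. Moving $e$ within $a(w)$ defines an amenable measure preserving equivalence relation on this space, and the walls are the leaves of a graphing of it of bounded degree. Almost every leaf of such a graphing has at most two ends \cite{Ad}, \cite[\S\S6, 8]{AL}. So the next lemma completes the proof of Proposition~\ref{p_walls}.

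\begin{lemma}
Almost no wall has two ends.
\end{lemma}
\begin{proof}
Let $a$ be a two-ended wall. For large $r$ there are edges $e\in a$ such that the ball $B(e,r)$ in the graph $a$ separates the two ends. By Lemma~\ref{l_rec}(a), applied to the sets of initial vertices of edges, we may assume that there are infinitely many. Choose such edges $e_0,e_1,\dots$ converging to one of the ends, and let $h_k$ be the component of $a\setminus B(e_k,r)$ that contains this end. The sets $h_k$ leave every finite set. Hence $b_k:=h_0+h_k$ is a finite subset of $a$ and $|b_k|\to\infty$.

If a $2$--cell has no edge in $B(e_k,r)$, then its edges in $a$ are all inside $h_k$ or all outside $h_k$, so the cell is not in $\delta h_k$. Therefore the cochains $\delta h_k$ are finite and fall into finitely many $G$--orbits. By (H2), $\delta h_k=\delta p_k$ with $|p_k|\le N$ for some $N$ independent of $k$. By (H1), $b_k+p_0+p_k=\delta D$ for a finite set $D$. Then
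\[
|\delta D\cap a|\ge|b_k|-2N\qquad\text{and}\qquad|\delta D\setminus a|\le2N,
\]
which contradicts \eqref{e_min} for large $k$.
\end{proof}

\subsection{Walls and cyclic subgroups}
\begin{lemma}\label{l_diffuse}
If all cyclic subgroups of $G$ are undistorted, then a wall system with connected one-ended walls is diffuse.
\end{lemma}
\begin{proof}
Otherwise, after passing to an extension of an invariant subset of positive measure, we have an equivariant map $W\to G/C$ with $C$ cyclic. Let $W_C$ be the fiber over the trivial coset, and put $q(e):=\mu\{w\in W_C\mid e\in a(w)\}$. This function is $C$--invariant, and its sum $Q$ over the $C$--orbits of edges equals $\sum_{e\in\mathcal E}\mu\{w\in W\mid e\in a(w)\}$, which is finite. If $C$ is trivial, this says that the walls are finite, which is false.

Let $C=\langle z\rangle$ be infinite, and put $\tau:=\inf_{k>0}d(1,z^k)/k>0$. The function
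\[
\beta(x):=\inf_{k\in\Z}\big(k+d(z^k,x)/\tau\big)
\]
is finite and Lipschitz on $G$, and $\beta(zx)=\beta(x)+1$. Evaluate it on edges at their initial vertices. Each $C$--orbit of edges has exactly one member with $\beta\in[t,t+1)$, so the number of such edges in $a(w)$ has integral $Q$ over $W_C$. Hence $\beta$ is proper on $a(w)$ for almost every $w\in W_C$.

If $\beta$ were bounded below on $a(w)$, its minimum would be attained on a finite non-empty set. This set depends $C$--equivariantly on $w\in W_C$, so it extends to a $G$--equivariant choice on $W$. By Lemma~\ref{l_rec}(a), this happens only on a null set. The same applies to $-\beta$. So $\beta$ is a proper Lipschitz function on almost every such wall, unbounded in both directions, and the wall has at least two ends.
\end{proof}

\section{The tree of orientations}\label{s_tree}

This section is devoted to the following theorem.

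\begin{theorem}\label{t_contact}
Let $G$ be an admissible, exact, non-amenable group without linear cofilling, for example an exact non-amenable $\PD_3$ group that is not hyperbolic. Let $W$ be the wall system of Proposition~\ref{p_walls}. Then $W\times W$ is not dissipative.
\end{theorem}

In view of Lemma~\ref{l_rec}, the conclusion says that for some $r$ and for a set of pairs of walls of positive measure, the $r$--neighborhoods of the two walls have infinite intersection. We assume that $W\times W$ is dissipative and derive a contradiction.

\subsection{Nesting}
\begin{lemma}\label{l_nest}
Almost every pair of walls $a,b$ has sides $A,B$ such that $A\cap B$ is finite.
\end{lemma}
\begin{proof}
The pairs of walls that both pass within distance $r$ of $1$ form a set of finite measure. So for almost every pair, only finitely many edges of $a$ are equal or adjacent to an edge of $b$. Remove these edges. Since $a$ is connected and one-ended, what remains has a component that is cofinite in $a$. Two adjacent edges of this component lie on a $2$--cell that has no edge in $b$, so all endpoints of its edges are on the same side of $b$. Call the other side $B$.

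In the same way, $a$ has a side $A$ that contains an endpoint of only finitely many edges of $b$. An edge of $\delta(A\cap B)$ belongs to $a$ or $b$ and has an endpoint in $A\cap B$. Hence $\delta(A\cap B)$ is finite. The complement of $A$ is infinite because $a$ is, so $A\cap B$ is finite by (H1).
\end{proof}

\subsection{Harmonic functions}\label{ss_harm}
Let $\widehat W$ be the space of pairs $(w,A)$, where $A$ is a side of $a(w)$ and each side has weight $1/2$. It is an extension of $W$, hence amenable. All our functions on $\widehat W$ will depend on $A$ only. Let $P$ be the operator of the simple random walk on $G$, and let $\widehat P$ be the corresponding averaging operator on $\widehat W$. For $F(A):=\mathbf 1_A(1)$ we have $(P^n\mathbf 1_A)(1)=(\widehat P^nF)(A)$.

The function $u:=\widehat PF-F$ is bounded and vanishes unless $\delta A$ has an edge at $1$, so $u\in L^2(\widehat W)$. By Lemma~\ref{l_amen}(b), the series $\sum_n\widehat P^nu$ converges in $L^2$ and almost everywhere. Therefore the function
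\[
h_A:=\lim_{n\to\infty}P^n\mathbf 1_A\colon G\to[0,1]
\]
exists for almost every $A$. It depends equivariantly on $A$, it satisfies $h_{G\setminus A}=1-h_A$, and
\begin{equation}\label{e_L2}
\int_{\widehat W}\big(h_A(1)-\mathbf 1_A(1)\big)^2<\infty .
\end{equation}
Since $\mathbf 1_A+\mathbf 1_B\le1+\mathbf 1_{A\cap B}$, we also have
\begin{equation}\label{e_sum}
h_A+h_B\le1\qquad\text{whenever $A\cap B$ is finite.}
\end{equation}

\subsection{Orientations}\label{ss_orient}
An {\sl orientation} is a choice $\sigma\colon a\mapsto\sigma(a)$ of a side of each wall, up to null sets. It is {\sl consistent} if $\sigma(a)\cap\sigma(b)$ is infinite for almost every pair of walls. Put
\[
\rho(\sigma,\tau):=\mu\{w\mid\sigma(a(w))\ne\tau(a(w))\}\in[0,\infty].
\]
If we view $\sigma$ as the indicator function on $\widehat W$ of the chosen sides, then $\rho(\sigma,\tau)=\|\sigma-\tau\|_2^2$. The group $G$ acts on orientations, preserving $\rho$ and consistency. For $x\in G$, let $o_x$ choose the side that contains $x$. A wall that separates $x$ from $y$ contains an edge of a fixed path between them, so $\rho(o_x,o_y)<\infty$. The orientations $o_x$ need not be consistent. Let $T_0$ be the set of consistent orientations at finite distance from them. It is a metric space on which $G$ acts by isometries.

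\begin{lemma}\label{l_tree}
The space $T_0$ is non-empty and $0$--hyperbolic, and the orbits of $G$ in $T_0$ are unbounded.
\end{lemma}
\begin{proof}
The set of $A$ with $h_A\equiv1/2$ is invariant and has finite measure by \eqref{e_L2}, so it is null. Enumerate $G=\{g_1=1,g_2,\dots\}$, and let $\sigma_0$ choose the side $A$ for which the first non-zero term of the sequence $h_A(g_i)-1/2$ is positive. If $A$ and $B$ are both chosen, then $h_A+h_B-1$ is positive somewhere, and so $A\cap B$ is infinite by \eqref{e_sum}. Where $\sigma_0$ and $o_1$ differ we have $|h_A(1)-\mathbf 1_A(1)|\ge1/2$. So $\sigma_0\in T_0$ by \eqref{e_L2}.

Given $\sigma_1,\dots,\sigma_4\in T_0$, let $m_{12|34}$ be the measure of the set of walls on which $\sigma_1=\sigma_2\ne\sigma_3=\sigma_4$, and define $m_{13|24}$ and $m_{14|23}$ similarly. If $a$ and $b$ are of two different types among these three, then the sets $\sigma_i(a)\cap\sigma_i(b)$ are all four intersections of a side of $a$ with a side of $b$. By consistency and Lemma~\ref{l_nest}, such pairs form a null set. So at most one of the three numbers is non-zero. We have
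\[
\rho(\sigma_1,\sigma_2)+\rho(\sigma_3,\sigma_4)=s+2m_{13|24}+2m_{14|23},
\]
where $s$ is the measure of the set of walls on which one orientation differs from the other three, and similarly for the other two pairings. Hence the two largest of the three sums are equal, which is $0$--hyperbolicity.

Suppose that $G\sigma_0$ is bounded. Then $G$ fixes a point $f$ of its closed convex hull in the affine Hilbert space $\sigma_0+L^2(\widehat W)$. We have $0\le f\le1$ and $f(A)+f(G\setminus A)=1$. The sets $\{\epsilon\le f\le1-\epsilon\}$ are invariant and have finite measure, so they are null. Thus $f$ is an invariant orientation with $\rho(f,o_1)<\infty$. The sides that $f$ does not choose show that the wall system is not essential, a contradiction.
\end{proof}

A $0$--hyperbolic space spans a canonical $\R$--tree, to which its isometries extend \cite[Chapter~2]{Chi}. Let $T$ be the tree spanned by $T_0$.

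\subsection{The double difference and arc stabilizers}
\begin{lemma}\label{l_arc}
The pointwise stabilizer of every non-degenerate arc of $T$ is trivial.
\end{lemma}
\begin{proof}
Suppose that $g\ne1$ fixes an arc $I$. After shrinking $I$ we have $I\subseteq[\sigma,\tau]$ with $\sigma,\tau\in T_0$. Let $\Delta\subseteq W$ be the set where $\sigma$ and $\tau$ differ. For $k\in\Z$ put $\sigma':=g^k\sigma$ and $\tau':=g^k\tau$. The segments $[\sigma,\tau]$ and $[\sigma',\tau']$ both run through $I$ in the same direction. In a tree, the length of their overlap is a double difference in the sense of \cite[1.1]{Min}, so
\[
|I|\le\tfrac12\big(\rho(\sigma,\tau')+\rho(\sigma',\tau)-\rho(\sigma,\sigma')-\rho(\tau,\tau')\big)
=\langle\sigma-\tau,\sigma'-\tau'\rangle_{L^2}\le\mu(\Delta\cap g^k\Delta).
\]
The set $E:=\Delta\times\Delta$ has finite measure, and $E\cap g^kE$ has measure at least $|I|^2$ for all $k$. So the points that lie in infinitely many of the sets $g^kE$ form a set of positive measure. As $g$ has infinite order, this contradicts dissipativity.
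\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_contact}]
The group $G$ is finitely generated and has unbounded orbits in $T$, so there is a minimal invariant subtree, and it is not a point. We use the following form of Rips theory, a special case of the corollary to the Main Theorem of \cite{Gui}. If a finitely generated group acts minimally and non-trivially on an $\R$--tree with trivial arc stabilizers, then either the tree is a line or the group splits over a cyclic group. In the first case $G$ embeds in $\mathrm{Isom}(\R)$ and is amenable. The second case is excluded by Lemma~\ref{l_split}.
\end{proof}

\section{Dispersive groups and acylindrical actions}\label{s_disp}

\subsection{Dispersive groups}\label{ss_disp}
\begin{defn}
A countable torsion-free group $H$ is {\sl dispersive} if $W_1\times W_2$ is dissipative whenever $W_1$ and $W_2$ are amenable $H$--spaces and $W_2$ is diffuse.
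\end{defn}

A cyclic group is dispersive, because its diffuse spaces are null.

\begin{theorem}\label{t_crit}
Let $G$ be admissible, exact and dispersive, and suppose that its cyclic subgroups are undistorted. Then $G$ has linear cofilling.
\end{theorem}
\begin{proof}
By (H1), $G$ is not virtually cyclic, so the one-point $G$--space is diffuse. Its square is not dissipative, so it is not amenable. This means that $G$ is non-amenable. If linear cofilling fails, the wall system $W$ of Proposition~\ref{p_walls} is amenable, and it is diffuse by Lemma~\ref{l_diffuse}. So $W\times W$ is dissipative, contrary to Theorem~\ref{t_contact}.
\end{proof}

\begin{lemma}\label{l_red}
Let $W_1,W_2$ be amenable $H$--spaces with $W_2$ diffuse. Suppose that $W_2$ maps equivariantly to a countable $H$--set whose point stabilizers are dispersive. Then $W_1\times W_2$ is dissipative. In particular, a torsion-free group with a dispersive subgroup of finite index is dispersive.
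\end{lemma}
\begin{proof}
Let $V\subseteq W_2$ be a fiber and $L$ its stabilizer. Then $W_1$ and $V$ are amenable $L$--spaces and $V$ is diffuse, so $W_1\times V$ is dissipative for $L$. If $E\subseteq W_1\times V$ has finite measure and $w\in E$, then $S_E(w)\subseteq L$, so $S_E(w)$ is finite for almost every $w\in E$. Now apply Lemma~\ref{l_rec}(b). For a subgroup $L$ of finite index, use the extension $W_2\times H/L$ of $W_2$.
\end{proof}

\subsection{Acylindrical actions}
An action of $H$ on a graph $\C$ is {\sl acylindrical} if for every $r$ there are $R$ and $N$ such that, for any two vertices at distance at least $R$, at most $N$ elements move both by at most $r$. The rest of this section proves the following.

\begin{prop}\label{p_acyl}
Let a countable torsion-free group $H$ act acylindrically on a countable connected hyperbolic graph $\C$, with dispersive vertex stabilizers. Suppose that $H$ acts continuously on a non-empty compact metrizable space $K$ that has an equivariant Borel map to $\Prob(\C^{(0)}\sqcup\partial\C)$. Then $H$ is dispersive.
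\end{prop}

The graph is not assumed to be locally finite. In this section $d$ is the metric of $\C$ and $(\cdot|\cdot)_\cdot$ is the Gromov product, extended to $\partial\C$. Rays and lines are geodesic up to a uniform additive error. Each geometric estimate below involves a bounded number of points. It is evident in a tree, and by tree approximation it holds in $\C$ with an additive error that depends only on the hyperbolicity constant. We fix
\[
k_0\ll k_1\ll k_2\ll k_3,
\]
each large compared with these errors and with the preceding constants. For vertices $p,q$ put
\[
U(p,q):=\{\xi\in\partial\C\mid(p|\xi)_q\le k_0\}.
\]
These are the boundary points that lie beyond $q$ as seen from $p$.

\begin{lemma}\label{l_fin}
There is $R\ge k_3$ with the following property. If $d(p,q)\ge R$, $\xi\in\partial\C$ and $x$ is a vertex, then only finitely many $g\in H$ satisfy $\xi\in gU(p,q)$ and $d(gp,x)\le k_3$.
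\end{lemma}
\begin{proof}
Let $g,g'$ be two such elements. The points $gq$ and $g'q$ lie near the rays from $gp$ and $g'p$ to $\xi$, at the same distance from their origins. So $g^{-1}g'$ moves both $p$ and $q$ by at most $3k_3$. Apply acylindricity with $r=3k_3$.
\end{proof}

It follows that only finitely many $g$ with $\xi\in gU(p,q)$ send $p$ into the $k_2$--neighborhood of a given bounded part of a ray or line.

Let $W_1,W_2$ be amenable $H$--spaces with $W_2$ diffuse. By Lemma~\ref{l_amen}(a), we may replace them by extensions and assume that there are equivariant maps
\[
\lambda_i\colon W_i\to\C^{(0)}\sqcup\partial\C .
\]
After splitting each $W_i$ into two invariant parts, we may assume that $\lambda_i$ takes values in only one of the two sets. If $\lambda_2$ takes values in $\C^{(0)}$, then Lemma~\ref{l_red} applies. So let $\lambda_2$ take values in $\partial\C$.

If $\lambda_1$ takes values in $\C^{(0)}$, cover $W_1\times W_2$ by the sets $E=\lambda_1^{-1}(p)\times\lambda_2^{-1}U(p,q)$ with $d(p,q)\ge R$. For $(w_1,w_2)\in E$, each $g\in S_E(w_1,w_2)$ fixes $p$ and has $\lambda_2(w_2)\in gU(p,q)$. So $W_1\times W_2$ is dissipative by Lemmas~\ref{l_fin} and~\ref{l_rec}(b).

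\subsection{Two boundary points}
It remains to treat the case in which both maps take values in $\partial\C$.

First, every fiber of $\lambda_2$ is null. Indeed, the stabilizer $H_\xi$ of a boundary point contains no pair of independent loxodromic elements, so it is virtually cyclic or has bounded orbits \cite[Theorem 1.1]{Os2}. In the second case it moves all points of a ray to $\xi$ by a uniformly bounded amount, and so it is finite by acylindricity. Being torsion-free, $H_\xi$ is cyclic. The preimage of the orbit $H\xi$ maps to $H/H_\xi$, so it is null because $W_2$ is diffuse.

In particular, $\lambda_1(w_1)\ne\lambda_2(w_2)$ almost everywhere. So $W_1\times W_2$ is covered, up to a null set, by countably many sets $E_1\times E_2$, where $E_1$ and $E_2$ have finite measure and
\[
\lambda_1(E_1)\subseteq U(p,q),\qquad\lambda_2(E_2)\subseteq U(q,p),\qquad d(p,q)\ge R .
\]
Fix one of them. By Lemma~\ref{l_rec}(b), it suffices to show that $S_{E_1\times E_2}(w_1,w_2)$ is finite almost everywhere. We will show that if it is infinite, then $\lambda_2(w_2)$ belongs to a countable set that depends only on $w_1$.

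Fix $w_1$, and write $\xi:=\lambda_1(w_1)$ and $S:=S_{E_1}(w_1)$. Every $g\in S$ satisfies $\xi\in gU(p,q)$. For $f,g\in S$ write $f\prec g$ if
\[
(fp|\xi)_{gp}\le k_1\qquad\text{and}\qquad d(fp,gp)\ge k_3 .
\]
Thus $gp$ is near the ray from $fp$ to $\xi$ and well ahead of $fp$. If some $g$ satisfies $f\prec g$, let $\pi(f)$ be such a $g$ with $d(fp,gp)$ least, ties being broken by the position of $f^{-1}g$ in a fixed enumeration of $H$. This defines a partial map $\pi$ from $S$ to itself, equivariantly in $w_1$. A {\sl backward orbit} is an infinite sequence $f_0,f_1,\dots$ with $\pi(f_{j+1})=f_j$.

\begin{lemma}\label{l_count}
For almost every $w_1$ there are only countably many backward orbits.
\end{lemma}
\begin{proof}
Let $S^\infty\subseteq S$ be the set of initial terms of backward orbits. Let each $f\in S^\infty$ send mass $1$ to $\pi(f)$, when this is defined. Each element of $S^\infty$ sends at most $1$ and receives at least $1$, and the set $\{w_1\mid1\in S^\infty\}\subseteq E_1$ has finite measure. By \eqref{e_mtp}, for almost every $w_1$ each element of $S^\infty$ has exactly one preimage in $S^\infty$. So a backward orbit is determined by its initial term.
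\end{proof}

\begin{lemma}\label{l_back}
For almost every $(w_1,w_2)$ such that $S':=S_{E_1\times E_2}(w_1,w_2)$ is infinite, there is a backward orbit $(f_j)$ with $f_jp\to\lambda_2(w_2)$.
\end{lemma}
\begin{proof}
Let $\ell$ be a line from $\eta:=\lambda_2(w_2)$ to $\xi$. Call $f\in S$ {\sl close} if $d(fp,\ell)\le k_2$, and in that case let $t(f)$ be the parameter of a point of $\ell$ nearest to $fp$. By Lemma~\ref{l_fin}, only finitely many close elements have $t$ in a given bounded interval.

We have $S'\subseteq S$. For $g\in S'$ the conditions $\xi\in U(gp,gq)$ and $\eta\in U(gq,gp)$ give $d(gp,\ell)\le2k_0$. For every close $f$, tree approximation gives the following.
\begin{itemize}
\item[(i)] If $f\prec g$, then $g$ is close and $t(g)\ge t(f)+k_3/2$.
\item[(ii)] If $g\in S'$ and $t(g)\ge t(f)+2k_3$, then $f\prec g$.
\item[(iii)] If $g$ is close, then $d(fp,gp)$ differs from $|t(f)-t(g)|$ by at most $3k_2$.
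\end{itemize}
For (i), note that the ray from $fp$ to $\xi$ joins $\ell$ after a distance of at most about $k_2$, which is much less than $k_3$.

If $t$ is bounded below on $S'$, then the set of $g\in S'$ for which no $f\in S'$ has $f\prec g$ is non-empty by (i) and finite by (ii). This set depends equivariantly on $(w_1,w_2)$, so by Lemma~\ref{l_rec}(a) we may disregard this case. Hence there are $g_0,g_1,\ldots\in S'$ with $t(g_{n+1})\le t(g_n)-4k_3$. Let $F_n$ be the set of close $f$ with
\[
t(g_n)-2k_3\le t(f)\le t(g_n)+k_3 .
\]
It is finite and contains $g_n$.

Suppose that $f$ is close and $t(f)<t(g_n)-2k_3$. Then $f\prec g_n$ by (ii), so $\pi(f)$ is defined and $d(fp,\pi(f)p)\le d(fp,g_np)$. By (i) and (iii), $\pi(f)$ is close and
\[
t(f)+k_3/2\le t(\pi(f))\le t(g_n)+k_3 .
\]
So iterating $\pi$ takes every element of $F_{n+1}$ into $F_n$, through close elements with increasing $t$. This defines maps $F_{n+1}\to F_n$ between finite non-empty sets. A point of their inverse limit gives a backward orbit of close elements with $t\to-\infty$, and its image in $\C$ converges to $\eta$.
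\end{proof}

Since the fibers of $\lambda_2$ are null, Lemmas~\ref{l_count} and~\ref{l_back} and Fubini's theorem show that $S'$ is finite almost everywhere. This proves Proposition~\ref{p_acyl}.\qed

\section{Subgroups of mapping class groups}\label{s_mcg}

Let $\Sigma$ be a connected orientable surface of genus $g$ with $m$ punctures, and let $\Mod(\Sigma)$ be its mapping class group. We use the following facts. In the last three, $3g-3+m\ge2$.
\begin{itemize}
\item[(M1)] $\Mod(\Sigma)$ is exact \cite{Ham,Kida} and virtually torsion-free \cite{FM}, and its cyclic subgroups are undistorted \cite{FLM}.
\item[(M2)] The curve graph $\C(\Sigma)$ is hyperbolic \cite{MM}, and the action on it is acylindrical \cite{Bo1}.
\item[(M3)] There is an equivariant Borel map from the sphere of projective measured laminations to $\Prob(\C(\Sigma)^{(0)}\sqcup\partial\C(\Sigma))$. A minimal filling lamination goes to the boundary point that it defines \cite{Kla}. Any other lamination goes to the uniform measure on the non-empty finite set of curves consisting of its closed leaves and the essential boundary curves of the subsurfaces filled by its other minimal components; compare \cite{Kida}.
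\item[(M4)] Let $\gamma$ be a curve. Cutting along $\gamma$ maps a finite index subgroup of its stabilizer to the product of the mapping class groups of the one or two components of $\Sigma\setminus\gamma$. The kernel is generated by the Dehn twist about $\gamma$ \cite[Proposition 3.20]{FM}.
\end{itemize}

\begin{prop}\label{p_mcg}
Every torsion-free subgroup $H$ of $\Mod(\Sigma)$ that does not contain $\Z^2$ is dispersive.
\end{prop}
\begin{proof}
We use induction on $3g-3+m$. If this number is at most $1$, then $\Mod(\Sigma)$ is virtually free. Apply Proposition~\ref{p_acyl} to a Cayley graph $\C$ of $\Mod(\Sigma)$, with $K=\C^{(0)}\sqcup\partial\C$.

Otherwise, by (M2), (M3) and Proposition~\ref{p_acyl}, it suffices to show that the stabilizer in $H$ of a curve $\gamma$ is dispersive. By Lemma~\ref{l_red} we may replace it by its finite index subgroup $L$ on which the cutting map of (M4) is defined.

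Suppose that $L$ contains a non-trivial power $z$ of the twist about $\gamma$. This element is central in $L$. Since $L$ contains no $\Z^2$, every element of $L$ has a non-zero power in $\langle z\rangle$. So the image of $L$ under the cutting map is a torsion group, hence finite by (M1). Then $L$ is virtually cyclic and torsion-free, so it is cyclic and therefore dispersive.

If $L$ contains no such power, the cutting map is injective on $L$. When there are two components, the kernels of the two projections of $L$ commute and intersect trivially. They cannot both be non-trivial, since $L$ is torsion-free and contains no $\Z^2$. So in every case $L$ embeds in the mapping class group of one component, and it is dispersive by induction.
\end{proof}

\begin{theorem}[Weak hyperbolization]\label{t_main}
Let $G$ be an admissible group that embeds in $\Mod(\Sigma)$ and does not contain $\Z^2$.
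\begin{itemize}
\item[\rm(a)] $G$ has linear cofilling.
\item[\rm(b)] If $G$ is a $\PD_n$ group, $n\ge3$, then it satisfies a linear isoperimetric inequality over $\F$ in dimension $n-2$.
\item[\rm(c)] If $G$ is a $\PD_3$ group, then it is hyperbolic, and in particular finitely presented.
\item[\rm(d)] If $G$ is a $\PD_3$ group, then it is the fundamental group of a closed hyperbolic $3$--manifold.
\end{itemize}
\end{theorem}
\begin{proof}
By (M1), $G$ is exact and its cyclic subgroups are undistorted. It is dispersive by Proposition~\ref{p_mcg}. So (a) follows from Theorem~\ref{t_crit}, and (b) and (c) follow from Lemma~\ref{l_dual}.

The boundary of a hyperbolic $\PD_3$ group is a $2$--sphere \cite{BM}. By \cite{OAI}, a hyperbolic group with this boundary acts properly and cocompactly by isometries on $\mathbb H^3$. Since $G$ is torsion-free, the action is free. This gives (d).
\end{proof}

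Only part (d) depends on the preprint \cite{OAI}.

\section{Other ambient groups and general remarks}\label{s_remarks}

\subsection{Products and relatively hyperbolic groups}
The proof of Theorem~\ref{t_main} uses three properties of the finitely generated ambient group $\Gamma=\Mod(\Sigma)$: it is exact, its cyclic subgroups are undistorted, and its torsion-free subgroups without $\Z^2$ are dispersive. The theorem holds for every $\Gamma$ with these properties.

They pass to finite direct products, because a torsion-free subgroup of a product that contains no $\Z^2$ embeds in a factor, as in the proof of Proposition~\ref{p_mcg}. They also pass from the peripheral subgroups of a finitely generated relatively hyperbolic group to the whole group. For the first two properties see \cite{Oz} and \cite{Os1}. For the third, apply Proposition~\ref{p_acyl} to the coned-off Cayley graph. The action on it is acylindrical \cite{Os2}, and its vertices and boundary points together form a compact metrizable space \cite{Bo2}.

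\subsection{What remains open}
Theorem~\ref{t_main} says nothing about $\PD_3$ subgroups that contain $\Z^2$. To realize them as $3$--manifold groups one would need a version for pairs with toral boundary, and for that an analogue of Lemma~\ref{l_diffuse} with $\Z^2$ in place of a cyclic group.

For an arbitrary exact non-amenable $\PD_3$ group, Theorem~\ref{t_contact} reduces weak hyperbolization to a question about its wall system: if pairs of walls meet in infinite sets with positive probability, must the group contain $\Z^2$? We cannot answer this even for linear groups. There an amenable action fixes a flag in place of a boundary point. In higher rank two generic flags determine a flat and not a line, so the argument of Lemma~\ref{l_back} does not apply.

\subsection{Index of terminology}
\begin{center}\small
\begin{tabular}{ll@{\qquad}ll}
admissible group & \ref{ss_cuts} & extension, $H$--space & \ref{ss_spaces}\\
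amenable space, exact group & \ref{ss_amen} & $h_A$, $\widehat W$ & \ref{ss_harm}\\
cut, side, minimal cochain & \ref{ss_cuts} & linear cofilling, $\|c\|$ & \ref{ss_cofill}\\
diffuse space & \ref{ss_amen} & mass transport & \ref{ss_spaces}\\
dispersive group & \ref{ss_disp} & orientation, $\rho$, $T_0$, $T$ & \ref{ss_orient}\\
dissipative space, $S_E$ & \ref{ss_spaces} & wall system, essential & \ref{ss_wall}
\end{tabular}
\end{center}

\end{document}
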